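\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\ls}{\leqslant}
\newcommand{\gs}{\geqslant}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ccX}{\mathscr{X}}
\newcommand{\ccY}{\mathscr{Y}}
\newcommand{\ccZ}{\mathscr{Z}}
\newcommand{\Om}{\Omega}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Gl}{Gl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
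\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theointro}{Theorem}
\renewcommand{\thetheointro}{\Alph{theointro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{The optimal degree for ample cotangent bundles on complete intersection varieties of large codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Brotbek proved that a general complete intersection variety in $\bP^N$ of dimension $n$, codimension $c\gs 3n-2$ and multidegree $(e,\dots,e)$ has ample cotangent bundle when $e\gs 2N+3$. We prove that for $N$ large the condition $e\gs 6$ suffices, and that $6$ cannot be lowered. For each $2\ls e\ls 6$ we also find the asymptotically exact threshold for ampleness, namely $c/n=(\sqrt e+\sqrt2)^2/(e-1)$. For intersections of quadrics this is $c/n=8$.
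\end{abstract}

\tableofcontents

\section{Introduction}

Let $X\subseteq\bP^N$ be a general complete intersection variety of dimension $n$ and codimension $c$. Debarre \cite{Deb05} conjectured that \emph{$\Om_X$ is ample if $c\gs n$ and the degrees of the equations are large}. The first result valid in all dimensions is the following one, obtained from explicit symmetric differential forms on deformations of Fermat type varieties.

\begin{theorem}[Brotbek \cite{Bro16}]\label{Brotbek}
If $c\gs 3n-2$ and $X$ has multidegree $(e,\dots,e)$ with $e\gs 2N+3$, then $\Om_X$ is ample.
\end{theorem}

The conjecture was then proved by Xie \cite{Xie18} and by Brotbek and Darondeau \cite{BD18}, with the degree bounds $N^{N^2}$ in \cite{Xie18} and $16c^2(2N)^{2N+2c}$ in the work of Deng \cite{Den20}. For $c\gs 2n-2$, Coskun and Riedl \cite{CR18} obtained the bound $\frac{(2n-2)(24n-28)}{N-3n+3}+2$. This allows equations of degree $3$ once $N\gs 48n^2-101n+53$, and they asked whether quadrics are allowed when $c\gg n$. For $c=3n-2$ all these bounds grow at least linearly with $n$.\\

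The purpose of this paper is to find the true bound in Theorem \ref{Brotbek} for large $N$. To do so we fix the degree and ask how large $c/n$ has to be. For $e\gs2$ set
$$\gamma_e:=\frac{(\sqrt e+\sqrt 2)^2}{e-1}.$$
This sequence is decreasing, with
$$\gamma_2=8,\quad \gamma_3=4.949\ldots,\quad\gamma_4=3.885\ldots,\quad\gamma_5=3.331\ldots,\quad\gamma_6=2.985\ldots$$

\begin{theointro}\label{theoA}
Fix $e\gs 2$ and $\ep>0$. Let $X\subseteq\bP^N$ be a general complete intersection variety of multidegree $(e,\dots,e)$, with $N$ large in terms of $e$ and $\ep$.
\begin{enumerate}
\item If $c\ls(\gamma_e-\ep)n$, then $\Om_X$ is not nef.
\item If $e\ls 6$ and $c\gs(\gamma_e+\ep)n$, then $\Om_X$ is ample.
\item If $e\gs 7$ and $c\gs\frac{2e+3}{e-1}\,n$, then $\Om_X$ is ample.
\end{enumerate}
\end{theointro}

The case $e=2$ answers the question of Coskun and Riedl for intersections of quadrics, with the best constant. Adding an argument which is uniform in large degrees, we obtain our main result.

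\begin{theointro}\label{theoB}
There is an integer $N_0$ with the following property. If $N\gs N_0$, $c\gs 3n-2$ and $e\gs 6$, then a general complete intersection variety in $\bP^N$ of codimension $c$ and multidegree $(e,\dots,e)$ has ample cotangent bundle. If $N\gs N_0$, $c=3n-2$ and $e\ls5$, its cotangent bundle is not nef.
\end{theointro}

In particular $2N+3$ can be replaced in Theorem \ref{Brotbek}, for all $N$, by an absolute constant. We do not compute $N_0$, and we only treat equal degrees. We expect $\gamma_e$ to be the threshold for $e\gs7$ as well, but we do not prove this.\\

The paper is organized as follows. In Section \ref{SectionSections} we construct sections of line bundles on universal families, using Demailly's holomorphic Morse inequalities. The curvature is a random matrix, which we control by a theorem of Haagerup and Thorbj\o rnsen. This gives symmetric differential forms as soon as $c/n>\gamma_e$. For other probabilistic curvature estimates see \cite{Dem11} and \cite{AG24}.

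These forms may vanish along a given curve in $\bP(\Om_X)$. Following Voisin \cite{Voi96} and Siu \cite{Siu04} one then differentiates them with respect to the equations, as in \cite{Bro14} and \cite{CR18}. Each derivative normally costs a positive twist, which we cannot afford. Section \ref{SectionCurves} contains the tools which remove this cost. First we reduce to derivatives governed by a linear space of bounded dimension moving along the curve. This step builds on the technique of linear sections of Riedl and Yang \cite{RY22}, and is close to the analysis of clustered families in \cite{CR20} and to the use of generic multipliers in \cite{CRan04}. Then we bound the degree of this linear space, by a second use of Section \ref{SectionSections}, and prove a splitting lemma.

In Section \ref{SectionAmple} we deduce that only derivatives of nonpositive cost are needed, and we prove Theorems \ref{theoA} and \ref{theoB}.\\

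\emph{Notation and conventions:} We work over $\bC$. Varieties are irreducible, and $\bP(\Om_X)$ parametrizes rank one quotients. For a vector bundle $G$ on a smooth projective curve, $G_{>s}$ is the step of the Harder--Narasimhan filtration with slopes $>s$, and
$$D(G):=\deg G_{>0}=\int_0^\infty\rk G_{>s}\,ds$$
is the largest degree of a subsheaf of $G$. We call $G$ \emph{seminegative} if $G_{>0}=0$. Recall that $G_{>0}$ is ample, that tensor products of seminegative bundles are seminegative, and that the filtration is compatible with finite covers \cite[Section 6.4]{Laz04}. A subspace of the generic fiber of $G$ is identified with the subbundle it defines.

\section{Sections on universal families}\label{SectionSections}

\subsection{The setting}

Let $V=\bC^{N+1}$ and $B=(S^eV^\vee)^{\oplus c}$. A point $f\in B$ defines $X_f\subseteq\bP^N$. We pair $S^eV^\vee$ with $S^eV$ by $\langle g,v^e\rangle=g(v)$, and give both spaces the Hermitian metrics induced by $V^{\otimes e}$. For subspaces $W\subseteq S^eV$ and $U\subseteq V$ set
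$$B(W):=\{f\in B\ \text{such that}\ f|_W=0\},\qquad I_U:=B(S^eU).$$
Thus $I_U$ consists of the equations vanishing on $U$.

Let $F$ be the variety of flags $x\subset\ell\subset V$ with $\dim x=1$ and $\dim\ell=2$. We use the same letters for the tautological bundles, and we set
$$E:=x^{e-1}\ell\subseteq S^eV,\qquad h:=c_1(x^\vee),\qquad h':=c_1((\ell/x)^\vee),\qquad L_t:=h'-th\quad(t\in\bQ).$$
Let $\ccX$ be the total space of $B(x^e)$ over $\bP^N$, and $\ccY$ that of $B(E)$ over $F$. If $X_f$ is a smooth complete intersection, their fibers over $f$ are $X_f$ and $\bP(\Om_{X_f})$. On the latter, $\cO(1)$ has class $L_1$. Since $L_{-2}$ is ample on $F$, the bundle $\Om_{X_f}$ is ample as soon as $L_t$ is nef on $\bP(\Om_{X_f})$ for some $t>1$.

\subsection{A lemma on Gaussian matrices}

\begin{definition}
A \emph{datum} consists of finite dimensional Hermitian spaces $H_0,H_1,K$, of Hermitian operators $Q_i$ on $H_i$, and of finitely many linear maps $a_{i\alpha}:H_i\to K$. It is \emph{$\rho$-admissible} if there are positive definite operators $X_1$ on $H_1$ and $Y$ on $K$ such that
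\begin{equation}\label{admissible}
\rho\sum_\alpha a_{1\alpha}X_1a_{1\alpha}^*<Y^{-1},\qquad
Q_1+\sum_\alpha a_{1\alpha}^*Ya_{1\alpha}>X_1^{-1},\qquad
Q_0+\sum_\alpha a_{0\alpha}^*Ya_{0\alpha}>0.
\end{equation}
\end{definition}

Given a datum and integers $c,m$, put $m_0=1$ and $m_1=m$. Let $G_{i\alpha}$ be independent $c\times m_i$ matrices of independent standard complex Gaussian variables. On $H_0\oplus(H_1\otimes\bC^m)$ consider
\begin{equation}\label{model}
Q:=Q_0\oplus(Q_1\otimes1),\qquad M:=c^{-1/2}\sum_{i,\alpha}a_{i\alpha}\otimes G_{i\alpha},
\end{equation}
where $M$ takes its values in $K\otimes\bC^c$. We use the following form of the main theorem of \cite{HT05}.

\begin{theorem}[Haagerup--Thorbj\o rnsen]\label{HT}
Let $G_1,\dots,G_r$ be independent $k\times k$ matrices of independent centered complex Gaussian variables of variance $1/k$. Let $P$ be a self-adjoint $*$-polynomial with matrix coefficients. Almost surely, the lower limit as $k\to\infty$ of the least eigenvalue of $P(G_1,\dots,G_r)$ is at least the minimum of the spectrum of $P(l_1+l_1'^*,\dots,l_r+l_r'^*)$. Here the $l_j,l_j'$ are the creation operators on the full Fock space of $\bC^{2r}$, which are isometries with pairwise orthogonal ranges.
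\end{theorem}

\begin{lemma}\label{Gaussian}
Let $\cD$ be a compact set of $\rho$-admissible data. There are $\kappa,\eta>0$ such that $Q+\kappa M^*M\gs\eta$ with probability tending to $1$ as $c\to\infty$, uniformly in the datum and in $m\ls\rho c$.
\end{lemma}

\begin{proof}
The norms $c^{-1/2}\|G_{i\alpha}\|$ are bounded with probability tending to $1$. So the conclusion for one datum extends to a neighborhood of it, and it suffices to treat one datum.

Take for $X_0$ a large multiple of the identity of $H_0$. There are $\ep>0$ and positive integers $p,q_0,q_1$ with $q_1/p>\rho$ such that
$$\sum_{i,\alpha}\frac{q_i}{p}a_{i\alpha}X_ia_{i\alpha}^*\ls(1-\ep)Y^{-1},\qquad Q_i+\sum_\alpha a_{i\alpha}^*Ya_{i\alpha}>X_i^{-1}\quad(i=0,1).$$
Deleting rows of the $G_{i\alpha}$ and adding columns only makes the statement stronger. We may thus suppose that $c=pk$ and $m_i=q_ik$. Cut the $G_{i\alpha}$ into $k\times k$ blocks. By Theorem \ref{HT} it is enough to prove that $Q+\kappa M^*M$ is strictly positive when each normalized block is replaced by $l_j+l_j'^*$.

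Write then $M=M'+M''$, where $M'$ contains the $l_j$ and $M''$ the $l_j'^*$. Set $X=X_0\oplus X_1$ and omit identity factors. Orthogonality of the ranges gives
$$M'^*YM'=\bigoplus_i\sum_\alpha a_{i\alpha}^*Ya_{i\alpha},\qquad M''XM''^*=\sum_{i,\alpha}\frac{q_i}{p}a_{i\alpha}X_ia_{i\alpha}^*.$$
The second identity shows that $\|Y^{1/2}M''X^{1/2}\|^2\ls1-\ep$. Hence, for every vector $v$,
$$|Y^{1/2}M'v|^2\ls\frac1\ep|Y^{1/2}Mv|^2+\frac1{1-\ep}|Y^{1/2}M''v|^2\ls\frac{\|Y\|}{\ep}|Mv|^2+\langle X^{-1}v,v\rangle.$$
With $\kappa=\|Y\|/\ep$ we get $Q+\kappa M^*M\gs Q+M'^*YM'-X^{-1}$, which is strictly positive.
\end{proof}

\subsection{An application of the Morse inequalities}

Let $T$ be a smooth projective variety with a subbundle $W\subsetneq S^eV\otimes\cO_T$ and a Hermitian $\bQ$-line bundle $\cA$. For a tangent vector $v$ at $\theta\in T$, let $\sigma(v):W_\theta\to W_\theta^\perp$ be the second fundamental form. For $f\in B(W_\theta)$ put
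$$M_f(v):=c^{-1/2}f\circ\sigma(v)\in W_\theta^\vee\otimes\bC^c.$$
We say that $(T,W,\cA)$ is \emph{modelled on} $\cD$ if at each point, in suitable linear coordinates on the tangent space, the curvature of $\cA$ and the map $M_f$ are given by \eqref{model}. Here the datum belongs to $\cD$, we have $m\ls\rho c$, and the entries of the $G_{i\alpha}$ are distinct orthonormal coordinates of $f$.

\begin{proposition}\label{Morse}
Let $\cD$ be a compact set of $\rho$-admissible data, and let $c$ be large in terms of $\cD$ and $\rho$. Suppose that $(T,W,\cA)$ is modelled on $\cD$. Then for every closed subvariety $\Theta\subseteq T$, some positive multiple of $\cA$ has a nonzero section on the total space of $B(W)|_\Theta$.
\end{proposition}

\begin{proof}
Take $\kappa\in\bQ$ and $\eta$ as in Lemma \ref{Gaussian}, and let $r$ be the rank of $B(W)$. We show that $\cA\otimes\cO(2\kappa r/c)$ is big on the bundle of lines of $B(W)|_\Theta$. Let $\theta$ be a smooth point of $\Theta$ and normalize $f$ by $|f|^2=r$. The curvature at $(\theta,[f])$ is the direct sum of a positive vertical form and of
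$$A(f):=(Q+2\kappa M_f^*M_f)|_{T_\theta\Theta}.$$
By the holomorphic Morse inequalities \cite{Dem85}, a Hermitian line bundle on a projective manifold is big if the top power of its curvature has positive integral over the set of points of index at most $1$. We apply this over a resolution of $\Theta$. It is then enough to prove, for $f$ uniformly distributed on the sphere $|f|^2=r$, that
\begin{equation}\label{MorseIntegral}
\bE\left[\det A(f)\cdot\mathbf 1_{\operatorname{index}A(f)\ls1}\right]>0.
\end{equation}

A standard Gaussian vector in $\bC^r$ has squared norm at most $2r$ with probability tending to $1$. So by Lemma \ref{Gaussian}, the probability $\pi$ that $A(f)\gs\eta$ fails tends uniformly to $0$. Choose a smooth function $\psi$ on $\mathbb R$ with $\psi(\lambda)\gs\log|\lambda|$, and with equality for $|\lambda|\gs\eta$. Put $H(f)=\tr\psi(A(f))$. With all operators restricted to $T_\theta\Theta$, we have
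$$dH=4\kappa\operatorname{Re}\tr\left(\psi'(A)M_f^*\,dM_f\right),\qquad 2\kappa\|M_f\psi'(A)\|^2=\|\psi'(A)(A-Q)\psi'(A)\|=O(1).$$
The dimension of $T_\theta\Theta$ is $O(c)$, and the Hilbert--Schmidt norm of $dM_f$ is $O(c^{-1/2}|df|)$. Therefore $H$ is Lipschitz with a bounded constant. Concentration of measure on the sphere \cite{Led01} gives $\bE\exp(2H)\ls C^2(\bE\exp H)^2$ with $C$ bounded.

Now $|\det A|\ls\exp H$ everywhere, and $\det A=\exp H$ when $A\gs\eta$. By the Cauchy--Schwarz inequality, the left side of \eqref{MorseIntegral} is at least $(1-2C\sqrt\pi)\,\bE\exp H$. This is positive for $c$ large.
\end{proof}

\subsection{Statements for two line bundles}

We first produce symmetric differential forms.

\begin{proposition}\label{Forms}
In each of the following cases, a positive multiple of $L_t$ has a nonzero section on $\ccY$ whenever $N\ls(1+\nu)c$.
\begin{enumerate}
\item The degree $e$ and $0<\nu<1/\gamma_e$ are fixed, $t>1$ is fixed close enough to $1$, and $c$ is large.
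\item One has $e\gs400$, $\nu=3/4$, $t=4$, and $c$ is larger than an absolute constant.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\rho=1+\nu$ and $\delta=e-1$. Let $v_0,v_1$ be an orthonormal basis of $\ell$ with $v_0\in x$. Nearby flags are spanned by $v_0+sv_1+a$ and $v_1+b$, with $s\in\bC$ and $a,b\perp\ell$. The Fubini--Study forms of $h$ and $h+h'$ are $|s|^2+|a|^2$ and $|a|^2+|b|^2$. So $L_t$ has curvature $|b|^2-t|a|^2-(1+t)|s|^2$. Differentiating the orthonormal basis $v_0^e$, $\sqrt e\,v_0^{e-1}v_1$ of $E$, we find
$$\sqrt c\,M_f(s,a,b)=\left(\sqrt e\,G_{11}a,\ \ G_{11}b+\sqrt\delta\,G_{12}a+\sqrt{2\delta}\,G_{01}s\right),$$
where the entries of the three matrices are distinct orthonormal coordinates of $f$. Thus $(F,E,\frac\tau\rho L_t)$ is modelled on a datum with $H_0=\bC$ and $H_1=K=\bC^2$, for every rational $\tau>0$.

For $0<p<1$ take $X_1=\diag(p/\delta,1-p)$, and take $Y$ slightly smaller than $\rho^{-1}\diag(\delta/(ep),1)$. The first condition in \eqref{admissible} holds. The other two hold provided that
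\begin{equation}\label{tau}
\tau t<\delta\left(1-\frac\nu p\right),\qquad\tau>\frac{p+\nu}{1-p},\qquad\tau(1+t)<2\delta.
\end{equation}
For $t\gs1$ the last inequality follows from the first. So a suitable $\tau$ exists if $tp(p+\nu)<\delta(p-\nu)(1-p)$. For $p=\delta/(e+\sqrt{2e})$, $t=1$ and $\nu=1/\gamma_e$ the two sides are equal. This gives the first case, by Proposition \ref{Morse}.

In the second case \eqref{tau} holds with $p=7/8$ and $\tau=14$. In the coordinates $\sqrt\delta\,s,\sqrt\delta\,a,b$, the datum depends continuously on $1/\delta\in[0,1/399]$. It is still admissible at $1/\delta=0$, with $X_1=\diag(p,1-p)$. So Proposition \ref{Morse} applies uniformly in $e$.
\end{proof}

The second statement will bound the degrees of linear spaces on which the equations degenerate.

\begin{proposition}\label{Pluecker}
Fix $e$, $u_0$ and rational numbers $\rho>\rho'>0$. Let $c$ be large and $N\ls\rho'c$. Let $T$ be the variety of pairs $(U,W)$ of given dimensions, with $U\subseteq V$, $1\ls\dim U\ls u_0$ and $W\subseteq S^eU$. Then for every closed subvariety $\Theta\subseteq T$, a positive multiple of
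$$\cA:=e\rho\,c_1(U^\vee)-c_1(W^\vee)$$
has a nonzero section on the total space of $B(W)|_\Theta$.
\end{proposition}

\begin{proof}
A tangent vector to $T$ is a pair $(\xi,\zeta)$ with $\xi\in\Hom(W,S^eU\cap W^\perp)$ and $\zeta\in\Hom(U,U^\perp)$, the complements being orthogonal. We have $\sigma(\xi,\zeta)=\xi+\hat\zeta$, where $\hat\zeta$ is the action of $\zeta$ on $W$ as a derivation. The two terms have orthogonal images. So $\cA$ has curvature $e\rho|\zeta|^2-|\hat\zeta|^2-|\xi|^2$.

Let $(\omega_\alpha)$ be an orthonormal basis of $S^{e-1}U$. Write $w\in W\subseteq S^{e-1}U\otimes U$ as $\sum\omega_\alpha\otimes w_\alpha$. Then
$$f(\hat\zeta w)=\sqrt e\sum_\alpha G_{1\alpha}\,\zeta(w_\alpha),$$
where the $G_{1\alpha}$ collect the orthonormal coordinates of $f$ on $S^{e-1}U\cdot U^\perp$. Similarly $f\circ\xi$ involves the coordinates of $f$ on $S^eU\cap W^\perp$. We are thus in the situation of \eqref{model} with $H_1=U^\vee$ and $K=W^\vee$, the map $a_{1\alpha}$ being the transpose of $w\mapsto\sqrt e\,w_\alpha$. We get
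$$\sum a_{1\alpha}a_{1\alpha}^*=e,\qquad Q_1+\sum a_{1\alpha}^*a_{1\alpha}=e\rho,\qquad\sum a_{0\alpha}^*a_{0\alpha}=1=-Q_0.$$
This datum is $\rho'$-admissible, with $Y=1+\ep$ and $X_1=(1+\ep)/(e\rho)$ for $\ep$ small. The data are parametrized by finitely many compact sets, since $\dim U\ls u_0$. Proposition \ref{Morse} applies.
\end{proof}

\section{Curves on generic complete intersection varieties}\label{SectionCurves}

In this section $N\ls 2c$ and $f\in B$ is \emph{generic}, in the sense that its coefficients are algebraically independent over $\Qb$. We fix a smooth projective curve $C$ with a nonconstant map to $\bP(\Om_{X_f})$. We write $x,\ell,E$ for the induced bundles on $C$, and $h,h'$ for the degrees on $C$ of the corresponding classes.

\subsection{Adding variables}

A finite list of subbundles of $V\otimes\cO_C$ and $S^eV\otimes\cO_C$ defines a map $\theta$ from $C$ to a product of Grassmannians. Let $\Theta$ and $\ccZ\subseteq\Theta\times B$ be the smallest closed subvarieties, defined over $\Qb$ and invariant under $\Gl(V)\times\Gl_c$, which contain $\theta(C)$ and $\theta(C)\times\{f\}$ respectively. We call them the \emph{loci} of the list. We always move the whole situation by a very general element of this group. Then, for very general $s\in C$, the point $(\theta(s),f)$ lies on no proper subvariety of $\ccZ$ defined over $\Qb$.

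To \emph{add a variable} is to replace $V$ by $V^+=V\oplus\bC$, with new coordinate $z$, and $f$ by a very general extension $f^+$. The curve and its bundles are unchanged, and $f^+$ is again generic. The following lemma describes the effect on $\ccZ$. From now on $U^\perp\subseteq V^\vee$ denotes the annihilator of $U$.

\begin{lemma}\label{OneStep}
Let $U\subseteq V$ and $W\subseteq S^eU$ be subspaces, and $Z\subseteq B(W)$ a subvariety. Let $Z^+$ be the closure of the set of all equations obtained from an extension to $V^+$ of a point of $Z$ by a substitution $z\mapsto z+\lambda$ with $\lambda\in U^\perp$. Let $f^+=f+zg+\cdots$ be a general extension of a general point $f\in Z$, and let $\cN\subseteq B(W)^\vee$ be the conormal space of $Z$ at $f$. Then the conormal space of $Z^+$ at $f^+$ is the pullback of
$$\{\nu\in\cN\ \text{such that}\ \nu(\lambda g)=0\ \text{for all}\ \lambda\in U^\perp\}.$$
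In particular $\codim Z^+<\codim Z$, unless $\cN$ annihilates $I_U$.
\end{lemma}

\begin{proof}
The map defining $Z^+$ is equivariant under the additive group $U^\perp$. By generic smoothness, it is therefore a submersion onto $Z^+$ at the point $(\lambda=0,f^+)$. The image of its differential there is the preimage of $T_fZ+U^\perp g$. For the last assertion, note that the products $\lambda g$ span $I_U$ as $\lambda$ and $g$ vary.
\end{proof}

Suppose that the subspaces making up $\theta(s)$ all lie in $U$ or in $S^eU$. Let $Z$ be the component through $f$ of the fiber of $\ccZ$ over $\theta(s)$. The substitutions fix $\theta(s)$, so after adding a variable the new fiber contains $Z^+$. If the list is $(x,\ell)$ and $U=\ell$, the new fiber equals $Z^+$. Indeed, the hyperplanes $z=\lambda$ are dense among those containing $\ell$, so $Z^+$ is invariant under the stabilizer of the flag.

\begin{proposition}\label{Reduction}
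Fix $e$ and $\ep>0$. There are constants $u_0$ and $C_0$ with the following property. After adding at most $\ep c+C_0$ variables, there is a subbundle $U\supseteq\ell$ of $V\otimes\cO_C$ of rank at most $u_0$ such that, if
$$W:=\ker\left(f:S^eU\to\cO_C^{\oplus c}\right),$$
the following holds. Take any list made of $x,\ell,U,W$ and at most six further subbundles of $U$ or $S^eU$. After adding at most $C_0$ more variables, its locus $\ccZ$ is the whole total space of $B(W)$ over $\Theta$.
\end{proposition}

\begin{proof}
\emph{Step 1: the choice of $U$.} Start with the list $(x,\ell)$. Let $Z\subseteq B(E)$ be the fiber of $\ccZ$ over a flag. It is irreducible, because the stabilizer of the flag is connected. Since $\ccZ\subseteq\ccY$ dominates $B$, we have $\codim Z\ls2n\ls2c$.

Let $\cN$ be the conormal space of $Z$ at a general point $f$. Each $g\in(S^{e-1}V^\vee)^{\oplus c}$ defines a map
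$$m_g:\cN\to(\ell^\perp)^\vee=V/\ell,\qquad m_g(\nu)(\lambda)=\nu(\lambda g).$$
Let $U(f)/\ell$ be the sum of the images of all the $m_g$. Equivalently, $U(f)$ is the smallest subspace containing $\ell$ such that $\cN$ annihilates $I_{U(f)}$. Adding a variable replaces $\cN$ by $\ker m_g$, with $g$ general. As $m_g$ has maximal rank, every $m_{g'}$ maps $\ker m_g$ into the image of $m_g$; otherwise a small perturbation of $g$ by $g'$ would have larger rank. Hence
\begin{equation}\label{chain}
U(f^+)/\ell\ \subseteq\ \operatorname{im}m_g\ \subseteq\ U(f)/\ell,\qquad\rk m_g=\codim Z-\codim Z^+.
\end{equation}
In one of the first $\lceil\ep c\rceil$ steps the codimension drops by at most $2/\ep$. From then on $\dim U(f)$ is at most $u_0:=2+2/\ep$, and it does not increase. After a bounded number of further steps we reach one for which both inclusions in \eqref{chain} are equalities.

\emph{Step 2: $Z^+$ is a union of linear spaces.} Consider this last step. Let $J$ be the closure of the set of translates, under the stabilizer of the flag, of the pairs $(f^+,V)$ with $f^+|_V\in Z$. It is a variety of pairs $(f^+,H)$, where $f^+\in Z^+$ and $H\supseteq\ell$ is a hyperplane of $V^+$. For a general pair, $U(f^+)$ lies in $H$ and depends only on $f^+|_H$. The general fiber of $J\to Z^+$ has dimension
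$$\dim\{H\supseteq\ell\}-\rk m_g=\dim\{H\supseteq U(f^+)\}.$$
So it consists of all the hyperplanes containing $U:=U(f^+)$.

It follows that the fiber of the rational map $f^+\mapsto U(f^+)$ is tangent, at its general point, to $I_H$ for general $H\supseteq U$. These spaces span $I_U$. The closure of the fiber is therefore invariant under translation by $I_U$. It is also invariant under $\Gl_c$. If $W$ is the kernel of $f^+$ on $S^eU$, the components of $f^+|_U$ span the annihilator of $W$. So $\Gl_c\cdot f^++I_U$ is dense in $B(W)$.

The rational map $U$ is equivariant and defined over $\Qb$. It thus defines a subbundle on $C$. We have shown that the locus of the list $(x,\ell,U,W)$ is the whole total space of $B(W)$.

\emph{Step 3: longer lists.} The further subspaces vary in Grassmannians of bounded dimension. So the locus of the longer list has bounded codimension in the total space of $B(W)$. Let $Z$ be a component of its fiber over $\theta(s)$. It is invariant under $\Gl_c$, and $B(W)=\mathfrak{gl}_c\cdot f+I_U$. Hence no nonzero conormal vector of $Z$ annihilates $I_U$. By Lemma \ref{OneStep}, each new variable lowers the codimension until it is zero.
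\end{proof}

We use Proposition \ref{Reduction} through \emph{leading terms}. Let $W''\subseteq W'$ be subbundles of $S^eV\otimes\cO_\Theta$. Let $S$ be a nonzero section of a vector bundle $G$ on an open subset of the total space of $B(W'')$ which meets $B(W')$. The conormal bundle of $B(W')$ in $B(W'')$ is $(W'/W'')^{\oplus c}$. If $S$ vanishes to order exactly $\mu\gs0$ along $B(W')$, its leading term is a nonzero section of
$$G\otimes S^\mu\left((W'/W'')^{\oplus c}\right)$$
on the corresponding open subset of $B(W')$. All our sections can be chosen over $\Qb$. A nonzero one on $\ccZ$ then remains nonzero on $C$.

\subsection{A degree inequality}

Fix $e$ and rational numbers $1<\rho_0<\rho'<\rho<3/2$. Suppose that $N\ls\rho_0c$ and that $c$ is large. Apply Proposition \ref{Reduction} with $\ep<\rho'-\rho_0$, so that $\dim V\ls\rho'c$ after all the variables are added. We get bundles $U$ and $W\supseteq E$ on $C$.

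\begin{proposition}\label{Degree}
Let $U_1\subseteq U$ and $W_1\subseteq W\cap S^eU_1$ be subbundles.
\begin{enumerate}
\item One has $\rk W_1\ls\rho\rk U_1$.
\item If $W/W_1$ is seminegative, then $\deg W_1^\vee\ls e\rho\deg U_1^\vee$.
\end{enumerate}
\end{proposition}

\begin{proof}
The pairs of subspaces $(U_1,W_1)$ of dimensions $u\ls u_0$ and $w$ form a variety of dimension at most $u\dim V+O(1)$. Vanishing on $W_1$ imposes $cw$ linear conditions on $f$. As $f$ is generic, $cw\ls u\rho'c+O(1)$. This gives the first point.

For the second, consider the list $(x,\ell,U,W,U_1,W_1)$. Apply Proposition \ref{Pluecker} to the image of $\Theta$ in the variety of pairs $(U_1,W_1)$. We get a nonzero section of a multiple $\cA^k$ on $B(W_1)$ over $\Theta$. Its leading term along $B(W)=\ccZ$ restricts to a nonzero section of $\cA^k\otimes S^\mu((W/W_1)^{\oplus c})$ on $C$. The second factor is seminegative, so $\cA\cdot C\gs0$.
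\end{proof}

\begin{corollary}\label{Bounds}
Set $\alpha=\dfrac{e(\rho-1)}{(e-2)\rho+1}$ and $\beta=\dfrac{2e(\rho-1)}{(e-3)\rho+2}$. Then
$$D(U/x)\ls\alpha h,\qquad D(U/\ell)\ls h'-(1-\beta)h+\frac{3\beta}{2e}(h'-h).$$
\end{corollary}

\begin{proof}
Let $(\Lambda,E_\Lambda)$ be $(x,x^e)$ or $(\ell,E)$, and let $r\in\{1,2\}$ be the common rank of these two bundles. For $s\gs0$ define $U^s$ and $W^s$ by $U^s/\Lambda=(U/\Lambda)_{>s}$ and $W^s/E_\Lambda=(W/E_\Lambda)_{>s}$. Contraction with a constant form of degree $e-1$ gives a morphism $W/E_\Lambda\to U/\Lambda$, which respects these filtrations. Hence $W^s\subseteq S^eU^s$.

Let $u$ and $w$ be the ranks of $U^s/\Lambda$ and $W^s/E_\Lambda$. By Proposition \ref{Degree}, $w\ls\rho u+r(\rho-1)$. If $u=0$ this forces $w=0$, since $\rho<3/2$. So in all cases $w\ls(\rho+r(\rho-1))u$. Integrating over $s$ gives
$$D(W/E_\Lambda)\ls(\rho+r(\rho-1))\,D(U/\Lambda).$$
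The second point of Proposition \ref{Degree} applies to $(U^0,W^0)$ and reads
$$\deg E_\Lambda^\vee-D(W/E_\Lambda)\ls e\rho\left(\deg\Lambda^\vee-D(U/\Lambda)\right).$$
For $r=1$ we have $\deg\Lambda^\vee=h$ and $\deg E_\Lambda^\vee=eh$. For $r=2$ we have $\deg\Lambda^\vee=h+h'$ and $\deg E_\Lambda^\vee=(2e-1)h+h'$. Substituting gives the two bounds.
\end{proof}

\subsection{A splitting lemma}

We need the description of the noncommutative rank of a space of matrices, see \cite{FR04} and \cite[Section 1]{DM17}.

\begin{theorem}\label{Hall}
Let $\cS$ be a space of linear maps $H\to H'$ between finite dimensional vector spaces over an infinite field. Let $p,q\gs1$ be integers such that $p\dim L\ls q\dim\cS L$ for every subspace $L\subseteq H$. Then for some $b\gs1$ there is an injective map $H^{\oplus pb}\to H'^{\oplus qb}$ all of whose blocks lie in $\cS$.
\end{theorem}

The usual statement has $p=q=1$ and $\dim H=\dim H'$. To reduce to it, replace $H,H'$ by $H^{\oplus p},H'^{\oplus q}$, and add to the source a summand on which all maps are allowed.

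We also use that an ample bundle $\cG$ on $C$ is generically generated by its sections after a finite cover. Indeed, $\cO(1)$ is not pseudo-effective on the bundle of lines of $\cG$. By \cite{BDPP13} it is negative on a covering family of curves. On a common cover, finitely many of these curves give line subbundles of $\cG$ of positive degree which span the generic fiber. A line bundle of positive degree acquires a section on a cyclic cover.

\begin{lemma}\label{Splitting}
Let $P$ and $R$ be vector bundles on $C$, with $P^\vee$ globally generated. Let $x\subseteq P$ and $y\subseteq R$ be line subbundles such that
$$\deg x^\vee>D(P/x)+D(R/y),\qquad\deg y^\vee>2D(P/x)+D(R/y).$$
Let $\cG$ be an ample bundle with a morphism $\cG\to(P\otimes R)/(x\otimes y)$. Let $R'\subseteq R$ be the saturated image of the induced map $\cG\otimes(P/x)^\vee\to R$. Then $y\not\subseteq R'$.
\end{lemma}

\begin{proof}
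Suppose that $y\subseteq R'$. After a finite cover, $\cG$ is generically generated by $\cS:=H^0(C,\cG)$. Each element of $\cS$ gives two compatible morphisms
$$(P/x)^\vee\to R\qquad\text{and}\qquad P^\vee\to R/y.$$
We apply Theorem \ref{Hall} over the function field of $C$. Injectivity being an open condition, the blocks can be taken in $\cS$ itself.

Among the subbundles $K\subseteq(P/x)^\vee$ which maximize $2\rk K-\rk\cS K$, choose one of largest rank. Let $P_1\supseteq x$ be its annihilator. Put $R_0=\cS K\subseteq R'$, $R_1=R'/R_0$ and $d_1=\deg(P_1/x)$.

For $K'\subseteq K$ we have $\rk R_0-\rk\cS K'\ls2(\rk K-\rk K')$. So Theorem \ref{Hall} applies to the transposed maps, and embeds $(R_0^\vee)^{\oplus b}$ as a subsheaf of $(P/P_1)^{\oplus2b}$. Therefore
\begin{equation}\label{R0}
\deg R_0\gs-2D(P/P_1)\gs-2\left(D(P/x)-d_1\right).
\end{equation}
By the choice of $K$, the induced maps $(P_1/x)^\vee\to R_1$ satisfy
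\begin{equation}\label{expand}
\rk\cS L\gs2\rk L+1\qquad\text{for every nonzero }L\subseteq(P_1/x)^\vee.
\end{equation}
Consider now the induced maps $P_1^\vee\to R/(R_0+y)$, the sum being saturated. There are two cases.\\

\emph{Case 1: these maps have no common kernel.} Let $L\subseteq P_1^\vee$ have rank $l$. If $l=1$, then $\cS L\neq0$. If $l\gs2$, then \eqref{expand} applied to $L\cap(P_1/x)^\vee$ shows that $\cS L$ has rank at least $2(l-1)\gs l$. By Theorem \ref{Hall} there is a morphism $(P^\vee)^{\oplus b}\to(R/y)^{\oplus b}$ whose kernel lies in $K^{\oplus b}$. Its image is dual to a subbundle of $P^{\oplus b}$ containing $x^{\oplus b}$. So this image has degree at least $b(\deg x^\vee-D(P/x))$. Its degree is also at most $bD(R/y)$, which contradicts the first hypothesis.\\

\emph{Case 2: the common kernel contains a line $\lambda$.} By \eqref{expand}, $\lambda$ does not vanish on $x$. Let $P'=\ker\lambda\subseteq P_1$. The map $(P_1/x)^\vee\to P'^\vee$ is generically an isomorphism. Its determinant vanishes on an effective divisor $\Delta$, and $\deg P'^\vee=\deg\Delta-d_1$.

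Each map $(P_1/x)^\vee\to R_1$ extends to $P'^\vee\to R_1(\Delta)$. Modulo the saturated image $y_1$ of $y$, this extension has no poles, because it is induced by $P_1^\vee/\lambda\to R/(R_0+y)$. So all the extensions take their values in
$$R_2:=R_1+y_1(\Delta)\subseteq R_1(\Delta),\qquad\deg R_2\ls\deg R_1+\deg\Delta.$$
They generate $R_2$ generically, so $R_2$ is nef. By \eqref{expand} and Theorem \ref{Hall}, $(P'^\vee)^{\oplus2b}$ embeds in $R_2^{\oplus b}$. Hence $\deg R_2\gs2\deg\Delta-2d_1$, and $\deg R_1\gs-2d_1$. Together with \eqref{R0} this gives $\deg R'\gs-2D(P/x)$. Then
$$\deg y^\vee=\deg(R'/y)-\deg R'\ls D(R/y)+2D(P/x),$$
which contradicts the second hypothesis.
\end{proof}

\section{Varieties with ample cotangent bundle}\label{SectionAmple}

\subsection{Statements}

Let $X\subseteq\bP^N$ be a general complete intersection variety of multidegree $(e,\dots,e)$. We prove the following three results.

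\begin{theorem}\label{Fixed}
Fix $e\gs2$ and $\gamma>\gamma_e$ such that $(e-1)\gamma>2e+2.9$. If $c$ is large and $c\gs\gamma n$, then $\Om_X$ is ample.
\end{theorem}

\begin{proposition}\label{Large}
There is an absolute constant $c_0$ such that $\Om_X$ is ample whenever $e\gs400$, $c\gs c_0$ and $c\gs8n/3$.
\end{proposition}

\begin{proposition}\label{Optimal}
Fix $e\gs2$ and $\gamma<\gamma_e$. If $n$ is large and $c\ls\gamma n$, then $\Om_X$ is not nef.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{theoA} and \ref{theoB}]
We have $(e-1)\gamma_e=e+2+2\sqrt{2e}$. This is larger than $2e+2.9$ for $2\ls e\ls6$, and smaller than $2e+3$ for $e\gs7$. So Theorem \ref{theoA} follows from Theorem \ref{Fixed} and Proposition \ref{Optimal}.

If $c\gs3n-2$ and $N$ is large, then $c$ is large and $c\gs2.99n$. Theorem \ref{Fixed} with $\gamma=2.99$ covers the finitely many degrees $6\ls e<400$, and Proposition \ref{Large} covers the others. The last assertion of Theorem \ref{theoB} is clear for $e=1$, and follows from $\gamma_5>3$ for $2\ls e\ls5$.
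\end{proof}

Ampleness is an open condition in families. So for Theorem \ref{Fixed} and Proposition \ref{Large} it suffices to take $f$ generic and to find $t>1$ such that $L_t\cdot C\gs0$ for every curve $C\to\bP(\Om_{X_f})$.

\subsection{Proof of Theorem \ref{Fixed}}

Choose a rational number $\gamma_*<\gamma$ which still satisfies both hypotheses. Put $\rho=1+1/\gamma_*$, so that $\rho<3/2$. The constants of Corollary \ref{Bounds} are
$$\alpha=\frac e{(e-1)\gamma_*+e-2}<\frac e{3e+0.9},\qquad\beta=\frac{2e}{(e-1)\gamma_*+e-3}<\frac{2e}{3e-0.1}.$$
Hence $3\alpha<1$ and $\alpha+\beta<1$. Fix $t>1$ so close to $1$ that $2(t-1)<1-\alpha-\beta$ and that Proposition \ref{Forms} applies with $\nu=1/\gamma_*$.

Suppose that a curve $C$ satisfies $L_t\cdot C<0$, that is $h'<th$. Then $h>0$, because $L_t$ is positive on the curves contained in a fiber over $X_f$. Adding variables, we may assume that $n=\lfloor c/\gamma\rfloor$. Choose rational numbers with $1+1/\gamma<\rho_0<\rho'<\rho$, and take $U$ and $W$ as in Section \ref{SectionCurves}. Corollary \ref{Bounds} gives
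\begin{equation}\label{small}
3D(U/x)<h,\qquad D(U/x)+D(U/\ell)<h'-(t-1)h<\min(h,h').
\end{equation}

\emph{Step 1: splitting off the tangent direction.} Define $U_1$ and $W_1$ by $U_1/\ell=(U/\ell)_{>0}$ and $W_1/E=(W/E)_{>0}$. As in Corollary \ref{Bounds}, $W_1\subseteq S^eU_1$. We claim that there are subbundles $U_2\subseteq U$ and $W_2\subseteq S^eU_2$ such that, on the generic fiber,
\begin{equation}\label{split1}
x\subseteq U_2,\qquad\ell\not\subseteq U_2,\qquad x^e\subseteq W_2,\qquad W_1=W_2+E.
\end{equation}

Define $P$ by $P/x=(U_1/x)_{>0}$, and let $R=U_1/P$, which is seminegative. If $\ell\subseteq P$, then $D(U/\ell)\gs\deg(P/x)+h'\gs h'$, against \eqref{small}. So the saturated image $y$ of $\ell$ in $R$ is a line bundle, and $\deg y^\vee\ls h'$. The bundle $R/y$ is a quotient of $U_1/\ell$, hence nef. Comparing degrees, we get
$$D(U/\ell)=D(P/x)+D(R/y)+(h'-\deg y^\vee).$$
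Since $D(P/x)\ls D(U/x)$, the inequalities \eqref{small} imply both hypotheses of Lemma \ref{Splitting}.

The bundle $\cG=(W_1/E)\otimes S^{e-2}V^\vee$ is ample. Contraction maps it to $S^2U_1/x\ell$, and from there to $(U_1\otimes R)/(x\otimes y)$. The further projection to the seminegative bundle $R\otimes R$ is zero. So $\cG$ maps to $(P\otimes R)/(x\otimes y)$. By Lemma \ref{Splitting}, there is a linear form $\lambda$ on the generic fiber of $R$ which vanishes on $R'$ but not on $y$.

View $\lambda$ as a form on $U_1$. It vanishes on $x$ but not on $\ell$. For $w\in W_1$, the contraction $\partial_\lambda w\in S^{e-1}U_1$ is annihilated by every form of degree $e-1$ vanishing at $x$. So $\partial_\lambda w$ lies in $x^{e-1}=\partial_\lambda E$. Thus \eqref{split1} holds with $U_2=\ker\lambda$ and $W_2=W_1\cap S^eU_2$.\\

\emph{Step 2: splitting off the point.} Define $W_3$ by $W_3/x^e=(W_2/x^e)_{>0}$. Apply Lemma \ref{Splitting} with $P=R=U$, $y=x$ and $\cG=(W_3/x^e)\otimes S^{e-2}V^\vee$. Its hypotheses hold because $3D(U/x)<h$. As in Step 1, we get a form $\lambda$ which does not vanish on $x$ and satisfies $\partial_\lambda W_3\subseteq x^{e-1}$. With $U_3=\ker\lambda$, we have on the generic fiber
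\begin{equation}\label{split2}
x\not\subseteq U_3,\qquad W_3=x^e\oplus(W_3\cap S^eU_3).
\end{equation}

\emph{Step 3: differentiating a symmetric form.} Apply Proposition \ref{Reduction} to the list obtained by adjoining $W_1,W_2,W_3,U_2,U_3$. Over $\Theta$ we have
$$\ccZ=B(W)\subseteq B(W_1)\subseteq B(W_2)\subseteq B(W_3),$$
and \eqref{split1} and \eqref{split2} hold at a general point of $\Theta$. We restrict all these total spaces to the equations which define smooth complete intersections. By Proposition \ref{Forms}, a multiple $kL_t$ has a nonzero section $S$ on $\ccY$. We view it as a section of $S^k\Om_{\ccX/B}(-k(t-1))$ on $\ccX$.

The map $B(W_3)\to\ccX$ is dominant. Indeed, consider the point $(\theta(s),f)$, and let $x'\in X_f$ be any point outside $\bP(U_3)$. Some element of $\Gl(V)$ fixes $U_3$ pointwise and sends $x$ to $x'$. By \eqref{split2}, $f$ still vanishes on the translate of $W_3$. So $(x',f)$ belongs to the image. As $f$ is generic, the image is dense. Thus $S$ is nonzero on $B(W_3)$. Let $S_2$ be its leading term along $B(W_2)$. The value of $S_2$ at a point $(\theta,f')$ depends only on $(x,W_3,W_2,f')$.

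On $B(W_1)$ the line $\ell$ is tangent to $X_{f'}$, so we can evaluate $S_2$ on $\ell$. Call the result $S_1$. We claim that $S_1\neq0$. Take a general point $(\theta,f')$ of $B(W_2)$. Since $n>u_0$, there is a tangent line $\ell'\not\subseteq U_2$ to $X_{f'}$ at $x$ on which $S_2(\theta,f')$ does not vanish. Some $g\in\Gl(V)$ fixes $U_2$ pointwise and sends $\ell$ to $\ell'$. The point $g\theta\in\Theta$ has the same $x,W_3,W_2$ as $\theta$. By \eqref{split1}, $f'$ vanishes on $gW_1$. Hence $S_1(g\theta,f')\neq0$.

Finally take the leading term of $S_1$ along $B(W)=\ccZ$ and restrict it to $C$. We obtain a nonzero section of
$$\cO_C(kL_t)\otimes S^\mu\left((W_2/W_3)^{\oplus c}\right)\otimes S^{\mu'}\left((W/W_1)^{\oplus c}\right)$$
for some $\mu,\mu'\gs0$. By construction $W_2/W_3$ and $W/W_1$ are seminegative. Therefore $L_t\cdot C\gs0$, a contradiction.\qed

\subsection{Large degrees}

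When $e$ is large we can afford the usual cost of differentiation.

\begin{proof}[Proof of Proposition \ref{Large}]
Let $C\to\bP(\Om_{X_f})$ be a curve. The locus $\ccZ\subseteq\ccX$ of the list $(x)$ dominates $B$, so it has codimension at most $n$. By Lemma \ref{OneStep} with $U=x$, after adding $n$ variables we have $\ccZ=\ccX$. The new ambient dimension is $c+2n\ls7c/4$. So Proposition \ref{Forms} gives a nonzero section $S$ of some $kL_4$ on $\ccY$.

Let $q=(x,\ell,f)$ be a very general point of the curve. As $\ccZ=\ccX$, the restriction of $S$ to the fiber $\bP(\Om_{X_f,x})$ is a nonzero form of degree $k$. Hence $S$ vanishes to order at most $k$ at $q$.

We use two kinds of derivations. The Lie algebra $\mathfrak{gl}(V)$ acts on the sections of each homogeneous line bundle. Moreover, in coordinates $Z_i$ on $V$, the expressions
$$(x_iZ_j-x_jZ_i)(x_{i'}Z_{j'}-x_{j'}Z_{i'})\,g,\qquad g\in(S^{e-2}V^\vee)^{\oplus c},$$
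are vector fields along the fibers of $\ccY\to F$, twisted by $2h$. Together these span $T_q\ccY$. Indeed, $\mathfrak{gl}(V)$ surjects onto the tangent space of $F$. The second family spans the equations vanishing to order two at $x$. The quotient of $B(E)$ by these equations is $\Hom(V/\ell,\bC^c)$, and it is spanned by the endomorphisms killing $\ell$, because $df_x$ is surjective.

So at each stage one of the derivations lowers the order of vanishing at $q$. After at most $k$ steps we get a section of $kL_4+2jh$, with $j\ls k$, which does not vanish at $q$. Therefore $L_2\cdot C\gs0$.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Proposition \ref{Optimal}]
Write $\sum s_kz^k=(1+ez)^c(1+z)^{-N-1}$. For $0\ls k\ls n$ we have $L_1^{n-1+k}h^{n-k}=s_k\deg X$ on $\bP(\Om_X)$. So $s_0,\dots,s_n$ are nonnegative if $\Om_X$ is nef. Taking the logarithmic derivative of the series gives
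$$(k+1)s_{k+1}=\left((e-1)c-n-1-(e+1)k\right)s_k-e(n+k)s_{k-1}.$$
Since $s_0=1$, two consecutive terms never both vanish.

Suppose that $\Om_X$ is nef along a sequence with $n\to\infty$ and $c/n\to\gamma'<\gamma_e$. After passing to a subsequence, the recurrence shows that all the limits $\sigma_j=\lim s_{n-j}/(s_n+s_{n-1})$, $j\gs0$, exist. They are nonnegative, they satisfy $\sigma_0+\sigma_1=1$, and for $j\gs1$
$$\sigma_{j-1}+2e\,\sigma_{j+1}=a\,\sigma_j,\qquad a:=(e-1)\gamma'-e-2<2\sqrt{2e}.$$
If some $\sigma_j$ with $j\gs1$ vanished, then all of them would. So the ratios $r_j=\sigma_{j-1}/\sigma_j$ are defined, and $r_j+2e/r_{j+1}=a$. In particular $r_j<a$. But
$$r_{j+1}-r_j=r_{j+1}+\frac{2e}{r_{j+1}}-a\gs2\sqrt{2e}-a>0,$$
so the sequence $(r_j)$ is unbounded. This is a contradiction.
\end{proof}

\end{document}
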